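\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On rational points of quintic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre conjecture with a full polynomial main term and a power saving
for every smooth del Pezzo surface of degree five over a number field, and for the Segre cubic.
\end{abstract}

\maketitle

\section{Introduction}

Del Pezzo surfaces are the classical testing ground for the distribution of rational points.
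Let $X$ be such a surface over a number field $k$, let $r$ be its Picard rank, $U$ the
complement of the lines and $H$ an anticanonical height. The conjecture of Manin \cite{FMT}
and Peyre \cite{Pe} predicts that
$$N(B) = \#\{x \in U(k) : H(x) \leq B\}$$
is asymptotic to $c_{X,H} B(\log B)^{r-1}$ for an explicit constant $c_{X,H}$. Its strong form
(see e.g.\ \cite[Conjecture 1.2]{BeD}) asks for a polynomial $Q$ of degree $r-1$ with leading
coefficient $c_{X,H}$, and for some $\delta > 0$, such that
\begin{equation}\label{strong}
N(B) = B\, Q(\log B) + O(B^{1-\delta}).
\end{equation}

Smooth surfaces of degree at least six with a rational point are toric and can be treated by
harmonic analysis \cite{BT}, so the first case without a dense group orbit is degree five.
Here de la Bret\`eche \cite{Br1} found the leading term for the split surface over $\Q$, and
Browning \cite{Bro} gave a second proof with a better error term. The split case was extended
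to number fields by Bernert and Derenthal \cite{BD}, and to all anticanonical heights by
Bernert, Derenthal and Wilsch \cite{BDW}. One non-split surface was treated by de la
Bret\`eche and Fouvry \cite{BF}, and the Galois general conic bundles over $\Q$ by Heath-Brown
and Loughran \cite{HBL}. In all these results the saving is at most logarithmic. A power saving
is available for an analogous problem over function fields \cite{BFG}, but \eqref{strong} does
not seem to appear in the literature for any smooth surface of degree five.\\

We prove it for all of them. Throughout, heights come from adelic metrics that are Lipschitz
at the infinite places, locally constant at the finite places, and given by an integral model
at almost all places. This covers $\prod_w \max_i |f_i(x)|_w$ for any finite set of sections
$f_i$ without common zero.

\begin{cor}\label{cor1}
Let $X$ be a smooth del Pezzo surface of degree five over a number field $k$, of Picard rank
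$r$. Let $U$ be the complement of the ten geometric lines and $H$ an anticanonical height.
Then \eqref{strong} holds for some $\delta > 0$ and a polynomial $Q$ of degree $r-1$ whose
leading coefficient is Peyre's constant.
\end{cor}

The same argument applies to the Segre cubic
\begin{equation}\label{segre}
x_1 + \ldots + x_6 = x_1^3 + \ldots + x_6^3 = 0.
\end{equation}
Vaughan and Wooley \cite{VW} determined the order of magnitude of the number of non-trivial
solutions, and de la Bret\`eche \cite{Br2} obtained the leading term with a logarithmic saving.

\begin{cor}\label{cor2}
The number of primitive solutions $x \in \Z^6$ of \eqref{segre} with $\max_i |x_i| \leq B$ and
$x_i + x_j \neq 0$ for all $i \neq j$ equals
$$B^2 Q(\log B) + O(B^{2-\delta})$$
for some $\delta > 0$ and a polynomial $Q$ of degree $5$.
\end{cor}

Both varieties parametrize points on the projective line, and the corollaries are instances of
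a statement about quotients in general. We call a smooth projective variety $X$ of positive
dimension over $k$ a \emph{linear quotient} if there is a torsor $\pi : V^{\circ} \to X$ under
a connected reductive group $G$, where $V^{\circ}$ is a $G$-stable open subset of a linear
representation $V$ of $G$ and $V \setminus V^{\circ}$ has codimension at least $2$. Smooth
projective split toric varieties, Grassmannians and many quiver moduli spaces are of this form.

For a cocharacter $\mu$ of $G_{\bar k}$ let $V_{\mu}$ be the sum of its non-negative weight
spaces in $V_{\bar k}$. Since $\mu$ can be conjugated into a fixed maximal torus, there are only
finitely many sets $GV_{\mu}$. We remove from $X$ the images of the closures of those that are
not dense in $V$. This leaves a dense open subset $U_0$ defined over $k$.

\begin{theorem}\label{thm}
Let $X$ be a linear quotient over a number field $k$ and let $U \subseteq U_0$ be a dense open
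subset. Let $H$ be a height attached to a big line bundle $L$, and let $a$ be the least real
number such that $aL + K_X$ is pseudo-effective. Then
$$Z(s) = \sum_{x \in U(k)} H(x)^{-s}$$
converges in $\Re s > a$, and for some $\delta > 0$ it continues holomorphically to
$\Re s > a - \delta$ except for a possible pole at $s = a$. Moreover,
\begin{equation}\label{main}
\#\{x \in U(k) : H(x) \leq B\} = \underset{s = a}{\rm res}\, \frac{Z(s) B^s}{s} + O(B^{a - \delta}).
\end{equation}
\end{theorem}

The residue is $B^a$ times a polynomial in $\log B$. We determine its degree and leading
coefficient only in the situation of the two corollaries. The proof gives a very small value
of $\delta$, which we have not tried to optimize.\\

We write $Z(s)$ as the average of a lattice point count over $G(k) \backslash G(\A)$, in the
manner of Sato and Shintani \cite{SS} and Bhargava \cite{Bh}. Reduction theory and a subdivision
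according to the signs of the weights, as in Levy's study of truncated theta integrals
\cite{Le}, turn this into integrals over orthants. The lattice points lie in very unbalanced
boxes. Those with a short side cannot be counted asymptotically, and they cannot be discarded
either, because they contribute to the lower coefficients of $Q$. We therefore never evaluate
the sum over the short variables. It is enough to know that the normalized count converges
exponentially fast as any set of coordinates on the orthant tends to infinity, and a polynomial
loss in the short variables does no harm (Lemma \ref{decomp}).\\

We write $\A$ for the adeles of $k$ and $w$ for its places. The letter $C$ denotes a
sufficiently large constant and $\varepsilon$ an arbitrarily small one, not necessarily the
same at each occurrence. Implied constants may depend on $\varepsilon$ and on the fixed data
$G$, $V$, $U$, $H$. For a real vector $\tau$ we write $|\tau|$ for its maximum norm and
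$\tau_J = (\tau_j)_{j \in J}$, with $|\tau_{\emptyset}| = 0$.

\section{Technical preparations}

This section contains four lemmas. The first is a form of reduction theory. For a parabolic
subgroup $P = M_PN_P$ of a connected reductive group $G$ over $\Q$, let $A_P$ be the maximal
split torus in the centre of $M_P$ and $\mathfrak{a}_P$ the Lie algebra of $A_P(\R)$. Let
$\mathfrak{a}_P^+$ be the closed cone on which the roots in $N_P$ are non-negative, and let
$2\rho_P$ be their sum with multiplicity. As usual, $G(\A_{\Q})^1$ is the common kernel of the
absolute values of the rational characters of $G$.

\begin{lemma}[Reduction theory]\label{reduction}
There are finitely many parabolic subgroups $P$, and finite measures $\nu_P$ of compact support
on $N_P(\R) \times G(\A_{\Q})^1$, such that
$$\int_{G(\Q) \backslash G(\A_{\Q})} F(g)\, dg
= \sum_P \int_{\mathfrak{a}_P^+} \int F(n e^T \gamma)\, d\nu_P(n, \gamma)\, e^{-2\rho_P(T)}\, dT$$
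for all non-negative measurable, or integrable, functions $F$.
\end{lemma}

\textbf{Proof.} We use Arthur's partition \cite[Lemma 6.4]{Ar}. For a fixed, sufficiently
regular $T_0$ it states that
$$\sum_P \sum_{\delta \in P(\Q) \backslash G(\Q)} F^P(\delta g, T_0)\, \tau_P(H_P(\delta g) - T_0) = 1,$$
where $P$ runs over the standard parabolic subgroups. In Iwasawa coordinates $g = n m e^T \kappa$
the first factor is the indicator function of a compact set of
$m \in M_P(\Q) \backslash M_P(\A_{\Q})^1$, and the second restricts $T$ to a translate of the
interior of $\mathfrak{a}_P^+$. We insert this and unfold. The quotient
$N_P(\Q) \backslash N_P(\A_{\Q})$ has a relatively compact fundamental domain. The finite part
of $n$, the element $m$ and the translation commute with $e^T$, and we absorb them, together with
$\kappa$, into $\gamma$. \hfill $\square$\\

Now let $X$ be a linear quotient. Since $V^{\circ}$ has trivial Picard group and only constant
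units, $\Pic X$ is the character group of $G$, both over $k$ and over $\bar k$. The sections of
the bundle attached to a character $\psi$ are the polynomials $f$ on $V$ with
$f(gv) = \psi(g) f(v)$. The anticanonical bundle corresponds to $\chi = \det_V$, and from now on
$\psi$ is the character of $L$. We write $\psi(\mu)$ for the pairing with a cocharacter.

\begin{lemma}\label{cochar}
Let $\mu$ be a non-trivial cocharacter such that $V_{\mu}$ meets $\pi^{-1}(U_0)$. Let
$\chi^+(\mu)$ and $2\rho(\mu)$ be the sums of its positive weights on $V$ and on the Lie algebra
$\mathfrak{g}$, respectively. Then
$$\psi(\mu) > 0, \qquad \chi^+(\mu) - 2\rho(\mu) \leq a \psi(\mu).$$
\end{lemma}

\textbf{Proof.} We work over $\bar k$. By the definition of $U_0$, the set $GV_{\mu}$ is dense.
Hence a non-zero section $f$ with character $\vartheta$ is non-zero at some
$v \in V_{\mu}$. As $f(\mu(t) v) = t^{\vartheta(\mu)} f(v)$ has a limit for $t \to 0$, we get
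$\vartheta(\mu) \geq 0$. So $\mu$ is non-negative on the pseudo-effective cone, and in particular
\begin{equation}\label{chi}
\chi(\mu) \leq a\psi(\mu).
\end{equation}

Suppose that $\vartheta$ is ample. Then $\{f \neq 0\} \cap V^{\circ}$ is affine, being a
$G$-torsor over an affine variety. Its complement in $\{f \neq 0\}$ has codimension at least $2$
and is therefore empty. If $\vartheta(\mu) = 0$, then $f$ does not vanish at
$\lim_{t \to 0} \mu(t) v$. This limit is then a point of $V^{\circ}$ fixed by $\mu$, which is
impossible. Thus $\vartheta(\mu) > 0$. A multiple of $L$ is the sum of an ample and an effective
class, so $\psi(\mu) > 0$.

By generic smoothness of $G \times V_{\mu} \to V$ there is $v \in V_{\mu}$ with
$\mathfrak{g} v + V_{\mu} = V$. For the filtrations by $\mu$-weights we have
$\mathfrak{g}_{\geq j} v \subseteq V_{\geq j}$. Hence $\mathfrak{g}/\mathfrak{g}_{\geq j}$
surjects onto $V/V_{\geq j}$ for every $j \leq 0$. Summing the dimensions over $j \leq 0$ gives
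$\chi^+(\mu) - \chi(\mu) \leq 2\rho(\mu)$, and \eqref{chi} completes the proof.
\hfill $\square$\\

We also need a geometric sieve with a power saving in lopsided boxes. The use of resultants
goes back to Ekedahl \cite{Ek} and Poonen \cite{Po}; see \cite{BHB} for another lopsided version.

Fix a finite set $S$ of primes, an integer $q$ composed of primes in $S$, and $C_0 \geq 1$. Let
$F_1, \ldots, F_l \in \Z[X_1, \ldots, X_m]$ be polynomials of bounded degree, not all zero, with
coefficients of size at most $R$. Put $\mathfrak{d}(u) = \gcd_i F_i(u)$, and let $\mathcal{S}$
be the set of $u \in \Z^m$ for which $\mathfrak{d}(u)$ has no prime factor outside $S$. Let
$\mathcal{N}(d)$ be the number of common zeros of the $F_i$ modulo $d$. Put
$$\mathfrak{S} = \prod_{p \notin S} \Bigl(1 - \frac{\mathcal{N}(p)}{p^m}\Bigr)$$
if the $F_i$ are coprime in $\Q[X_1, \ldots, X_m]$, and $\mathfrak{S} = 0$ otherwise.

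\begin{lemma}[Geometric sieve]\label{sieve}
Let $\xi \ll 1$ be a function on $(\Z/q\Z)^m$ with mean value $\bar{\xi}$. Suppose that the
$S$-part of $\mathfrak{d}(u)$ is at most $C_0$ whenever $\xi(u) \neq 0$. Let $W$ be supported in
$[-C_0, C_0]^m$, with supremum and Lipschitz constant at most $1$. Let
$B_1, \ldots, B_m \geq B \geq 1$ and $B_{\ast} = B_1 \cdots B_m$. Then
$$\frac{1}{B_{\ast}} \sum_{u \in \mathcal{S}} \xi(u)
W\Bigl(\frac{u_1}{B_1}, \ldots, \frac{u_m}{B_m}\Bigr)
= \mathfrak{S}\, \bar{\xi} \int_{\R^m} W + O\bigl(R^C B_{\ast}^{\varepsilon} B^{-1/3}\bigr).$$
\end{lemma}

\textbf{Proof.} All sums over $u$ are restricted to $u_i \ll B_i$. A non-zero polynomial of
bounded degree vanishes at $O(B_{\ast}/B)$ such points. If the $F_i$ have a non-constant
primitive common factor $f$, then $f(u) \mid \mathfrak{d}(u)$, and so $|f(u)| \leq C_0$ for every
$u$ that contributes. This proves the lemma in that case.

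Otherwise let $f_1$ be one of the non-zero $F_i$, and choose a linear combination $f_2$ of the
$F_i$, with bounded integer coefficients, that is coprime to $f_1$. Choose a bounded non-zero
$e \in \Z^m$ at which the leading form of $f_1$ takes a value $c \neq 0$. Let $\Delta(u)$ be the
resultant of $f_1(u + te)$ and $f_2(u + te)$ with respect to $t$; if $f_1$ is constant, put
$\Delta = c$. Then $\Delta$ is a non-zero polynomial with coefficients $O(R^C)$. It is invariant
under translation by $e$, and $\mathfrak{d}(u + te) \mid \Delta(u)$ for all $t \in \Z$. The
polynomial $t \mapsto f_1(u + te)$ has leading coefficient $c$, so it has
$O(|c| d^{\varepsilon})$ roots modulo any squarefree $d$.

We discard the $u$ with $\Delta(u) = 0$ and detect $\mathcal{S}$ by M\"obius inversion over the
squarefree $d \mid \mathfrak{d}(u)$ coprime to $S$. Put $D = B^{1/3}$. Averaging over the shifts
$u \mapsto u + te$ with $0 \leq t \leq B$, and using the divisor bound, we see that the terms
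$d > D$ contribute
$$\ll \frac{1}{B} \sum_{\Delta(u) \neq 0}\ \sum_{\substack{d \mid \Delta(u)\\ d > D}}
|c| d^{\varepsilon} \Bigl(\frac{B}{d} + 1\Bigr) \ll \frac{R^C B_{\ast}^{1 + \varepsilon}}{D}.$$
For $d \leq D$ we restore the discarded $u$ at a cost $O(DB_{\ast}/B)$ and split into residue
classes modulo $dq$. The sum of $W$ over one class is $B_{\ast} (dq)^{-m}(\int W + O(d/B))$. So
these terms give
$$B_{\ast}\, \bar{\xi} \int W \sum_{\substack{d \leq D\\ (d, S) = 1}}
\frac{\mu(d) \mathcal{N}(d)}{d^m} + O\Bigl(\frac{B_{\ast} D^2}{B}\Bigr),$$
where $\mu(d)$ is the M\"obius function. If $p$ divides neither $c$ nor the content of $\Delta$,
then $\Delta$ vanishes modulo $p$ on $O(p^{m-2})$ lines in direction $e$, and each of them
contains $O(1)$ zeros of $f_1$. Hence $\mathcal{N}(d) \ll R^C d^{m - 2 + \varepsilon}$ for
squarefree $d$, and we can complete the $d$-sum with an admissible error. \hfill $\square$\\

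The last lemma is the source of the analytic continuation. The functions $g_J$ are formed by
inclusion--exclusion, as in Hoeffding's decomposition in statistics \cite{Ho}.

\begin{lemma}\label{decomp}
Let $f \ll M$ be a function on $[0, \infty)^{\ell}$. Suppose that for every proper subset $J$ of
$\{1, \ldots, \ell\}$ there is a function $f_J$ of $\tau_J$ such that
\begin{equation}\label{hyp}
f(\tau) - f_J(\tau_J) \ll_{\varepsilon} M
\exp\Bigl(C_1|\tau_J| - \frac{1}{3} \min_{j \notin J} \tau_j + \varepsilon |\tau|\Bigr)
\end{equation}
for a fixed $C_1 \geq 0$ and all small $\varepsilon > 0$. Put $f_{\{1, \ldots, \ell\}} = f$ and
$g_J = \sum_{I \subseteq J} (-1)^{\#(J \setminus I)} f_I$. Then
$$f(\tau) = \sum_{J \subseteq \{1, \ldots, \ell\}} g_J(\tau_J), \qquad
g_J(\tau_J) \ll M e^{-\eta |\tau_J|}$$
for some $\eta > 0$ depending only on $C_1$ and $\ell$.
\end{lemma}

\textbf{Proof.} The identity is M\"obius inversion on subsets. Put $Y = |\tau_J|$. If $Y = 0$,
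the bound follows from \eqref{hyp} at $\tau = 0$. Let $Y > 0$ and $\Lambda = 6(C_1 + 1)$. At most
$\ell - 1$ of the $\tau_j$, $j \in J$, are smaller than $Y$. So there is $Y_1 = Y\Lambda^{-i}$
with $1 \leq i \leq \ell$ such that none of them lies in $(Y_1/\Lambda, Y_1]$. The set
$K = \{j \in J : \tau_j > Y_1\}$ is not empty.

Given $I \subseteq J$, define $\tau^{\ast}$ by $\tau^{\ast}_j = \tau_j$ for $j \in I$ and
$\tau^{\ast}_j = \Lambda Y$ otherwise. We apply \eqref{hyp} at $\tau^{\ast}$, once with the set
$I$ (unless it is the full set) and once with $I \setminus K$. With
$\varepsilon = \Lambda^{-\ell-1}/12$ this gives
$$f_I(\tau_I) - f_{I \setminus K}(\tau_{I \setminus K})
\ll M e^{\varepsilon \Lambda Y}\bigl(e^{C_1Y - \Lambda Y/3} + e^{C_1Y_1/\Lambda - Y_1/3}\bigr)
\ll M e^{-Y_1/12}.$$
Since $K \neq \emptyset$, we have
$\sum_{I \subseteq J} (-1)^{\#(J \setminus I)} f_{I \setminus K} = 0$. The lemma follows with
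$\eta = \Lambda^{-\ell}/12$. \hfill $\square$

\section{Proof of Theorem \ref{thm}}

Since $X$ is projective, $X(k)$ is the disjoint union of the images of the rational points on
finitely many twists of $V^{\circ}$ by classes in $H^1(k, G)$; see \cite[\S 5.3]{Sk}. Each twist
is an open subset of a linear representation of an inner form of $G$, and it defines the same set
$U_0$. We may treat the twists one at a time. Thus we put $V_U = \pi^{-1}(U)$ and let $Z(s)$
denote the sum over $\pi(V_U(k)) = V_U(k)/G(k)$. Throughout, $s$ lies in a fixed vertical strip.

The metric on $L$ gives positive functions $h_w(v) = |f(v)|_w/\|f(\pi(v))\|_w$ on
$V^{\circ}(k_w)$, where $f$ is any local section that does not vanish at $\pi(v)$. They satisfy
$$h_w(gv) = |\psi(g)|_w h_w(v), \qquad H(\pi(v)) = \prod_w h_w(v) \quad (v \in V^{\circ}(k)).$$
Fix Haar measures $dg_w$ that give $G(\mathcal{O}_w)$ volume $1$ for almost all $w$. We choose
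smooth (for finite $w$, locally constant) functions $\phi_w \geq 0$ with compact support in
$V^{\circ}(k_w)$ such that
\begin{equation}\label{orbital}
\int_{G(k_w)} \phi_w(g^{-1} v)\, dg_w = 1 \quad \text{for all } v \in V^{\circ}(k_w).
\end{equation}
This is possible for the following reason. The images of $V^{\circ}(k_w)$ and of its twists form
a partition of $X(k_w)$ into open sets, so they are compact. Hence there is a test function whose
orbital integrals are all positive, and we divide by them.

For almost all $w$ we can and do take for $\phi_w$ the indicator function of
$V^{\circ}(\mathcal{O}_w)$. Indeed $X(k_w) = X(\mathcal{O}_w)$, and the fibre over an integral
point is a trivial $G$-torsor over $\mathcal{O}_w$ by Lang's theorem and Hensel's lemma.
Moreover, $h_w = 1$ on $V^{\circ}(\mathcal{O}_w)$ for almost all $w$. Put
$\Phi_s = \prod_w \phi_w h_w^{-s}$, a function on $V(\A)$. As $G(k)$ acts freely on $V_U(k)$,
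unfolding and \eqref{orbital} give
\begin{equation}\label{zeta}
Z(s) = \int_{G(k) \backslash G(\A)} |\psi(g)|^{-s} \Theta_s(g)\, dg, \qquad
\Theta_s(g) = \sum_{v \in V_U(k)} \Phi_s(g^{-1} v).
\end{equation}
For real $s$ all terms are non-negative, and convergence for $s > a$ will become clear below.

We now regard $G$ as a group over $\Q$ by restriction of scalars, and $V(k)$ as a vector space
over $\Q$, of dimension $m$ say. We apply Lemma \ref{reduction} and fix one parabolic subgroup
$P$. Choose coordinates $v_1, \ldots, v_m$ in which $A_P$ acts diagonally, with weights
$\beta_1, \ldots, \beta_m$. We subdivide $\mathfrak{a}_P^+$ into finitely many rational
simplicial cones on which no $\beta_i$ changes sign, and we fix one of them:
$$T = \tau_1 \mu_1 + \ldots + \tau_{\ell} \mu_{\ell}, \qquad \tau_j \geq 0,$$
where the $\mu_j$ are cocharacters of $A_P$. On this cone
$\chi^+(T) = \sum_i \max(\beta_i(T), 0)$ is linear. Write $|\psi(e^T)| = e^{\psi(T)}$. Up to a
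constant factor, the cone contributes
\begin{equation}\label{cone}
\int_{[0, \infty)^{\ell}} \theta_s(\tau)\, e^{\chi^+(T) - 2\rho_P(T) - s\psi(T)}\, d\tau, \qquad
\theta_s(\tau) = e^{-\chi^+(T)} \int \Theta_s(n e^T \gamma)\, d\nu_P(n, \gamma).
\end{equation}

Next we put $\Theta_s$ into the shape required by Lemma \ref{sieve}. Let $f_1, \ldots, f_b$
generate the ideal of $V \setminus V^{\circ}$, and let $F_1, \ldots, F_l$ be the coefficients of
$N_{k/\Q}(t_1f_1 + \ldots + t_bf_b)$ as a polynomial in $t_1, \ldots, t_b$, with denominators
cleared. For almost all $p$, a vector $v \in \Z_p^m$ lies in
$\prod_{w \mid p} V^{\circ}(\mathcal{O}_w)$ if and only if some $F_i(v)$ is a unit. Recall that
$\gamma$ lies in a compact set. After rescaling the coordinates and choosing $S$ and $q$ large
enough, only $v \in \Z^m$ contribute to $\Theta_s(g)$ for $g = ne^T\gamma$, and
\begin{equation}\label{shape}
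\Phi_s(g^{-1} v) = \xi_{s, \gamma}(v)\, \mathbf{1}_{\mathcal{S}}(v)\,
\Phi_{s, \infty}\bigl(\gamma_{\infty}^{-1} n_T^{-1} e^{-T} v\bigr), \qquad n_T = e^{-T} n e^T.
\end{equation}
Here $\xi_{s, \gamma} \ll 1$ is the product of the factors above $S$ and has period $q$. On its
support the $S$-part of $\gcd_i F_i(v)$ is bounded, because $\phi_w$ has compact support in
$V^{\circ}(k_w)$. The archimedean factor $\Phi_{s, \infty}$ is bounded, has fixed compact support,
and has Lipschitz constant $O(1 + |s|)$. The elements $n_T$ stay in a compact set. In particular,
every contributing $v$ satisfies
\begin{equation}\label{box}
v_i \ll e^{\beta_i(T)} \qquad (1 \leq i \leq m),
\end{equation}
and therefore $\theta_s(\tau) \ll 1$.

Call an index $j$ \emph{good} if $V_{\mu_j}$ contains a point of $V_U(k)$, and \emph{bad}
otherwise. If $\beta_i(\mu_j) < 0$, then $\beta_i(T) \leq -\tau_j$. So for $\tau_j \geq C$ the
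bound \eqref{box} forces $v \in V_{\mu_j}$. Hence $\theta_s(\tau) = 0$ unless $\tau_j \leq C$ for
all bad $j$. For good $j$ we apply Lemma \ref{cochar} to $\mu_j$, viewed as a cocharacter of $G$
over $k$. Restriction of scalars multiplies all quantities in that lemma by $[k : \Q]$, so
\begin{equation}\label{aj}
p_j := \psi(\mu_j) > 0, \qquad a_j := \frac{\chi^+(\mu_j) - 2\rho_P(\mu_j)}{p_j} \leq a.
\end{equation}
This proves that \eqref{cone}, and hence $Z(s)$, converges absolutely in $\Re s > a$.\\

We come to the main step. Let $J$ be a proper subset of $\{1, \ldots, \ell\}$ and
$Y = \min_{j \notin J} \tau_j$. We claim that there is a measurable function $\theta_{s, J}$ of
$\tau_J$, entire in $s$, such that
\begin{equation}\label{stab}
\theta_s(\tau) - \theta_{s, J}(\tau_J) \ll (1 + |s|)\, e^{C|\tau_J| - Y/3 + \varepsilon |\tau|}.
\end{equation}

Put $T_J = \sum_{j \in J} \tau_j \mu_j$ and decompose $\Q^m = V_- \oplus V_0 \oplus V_+$ as
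follows. The coordinates in $V_0$ are those whose weight vanishes on all $\mu_j$ with
$j \notin J$. Every other weight is negative or positive on one of these $\mu_j$, and we put the
coordinate into $V_-$ or $V_+$ accordingly. Then $\beta_i(T) \leq -Y$ on $V_-$,
$\beta_i(T) = \beta_i(T_J)$ on $V_0$, and $\beta_i(T) \geq Y$ on $V_+$. Let $\chi_0^+(T_J)$ be the
part of $\chi^+(T)$ that comes from $V_0$. Similarly, if $\log n = \sum_{\alpha} X_{\alpha}$ is the
decomposition into root spaces, then $\log n_T = \sum_{\alpha} e^{-\alpha(T)} X_{\alpha}$. Keeping
only the roots that vanish on all $\mu_j$ with $j \notin J$, we obtain an element $n_J$ that
depends only on $n$ and $\tau_J$, and $n_T = n_J + O(e^{-Y})$.

Let $v_0$ run over the integral points of $V_0$ for which $v_0 + V_+$ meets $V_U(k)$. The $F_i$
do not all vanish on such a slice. Let $\mathfrak{S}(v_0)$ be the singular series of their
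restrictions, and let $\bar{\xi}_{s, \gamma}(v_0)$ be the mean of $\xi_{s, \gamma}$ on the slice.
We define
\begin{multline*}
\theta_{s, J}(\tau_J) = e^{-\chi_0^+(T_J)} \int \sum_{v_0} \mathfrak{S}(v_0)\,
\bar{\xi}_{s, \gamma}(v_0)\\
\times \int_{V_+ \otimes \R} \Phi_{s, \infty}\bigl(\gamma_{\infty}^{-1} n_J^{-1}
(e^{-T_J} v_0 + z)\bigr)\, dz\, d\nu_P(n, \gamma).
\end{multline*}
Only $O(e^{\chi_0^+(T_J)})$ vectors $v_0$ occur, and all of them are of size $O(e^{C|\tau_J|})$.
In particular $\theta_{s, J} \ll 1$, so in proving \eqref{stab} we may assume that $Y$ is large.

By \eqref{box}, the component in $V_-$ of any $v$ contributing to $\theta_s(\tau)$ now vanishes,
so $v$ lies on one of the above slices. On each slice the points outside $V_U(k)$ lie on a
hypersurface of bounded degree. Including them changes $\theta_s(\tau)$ by $O(e^{-Y})$. Replacing
$n_T$ by $n_J$ in \eqref{shape} changes it by $O((1 + |s|) e^{-Y})$. Finally we apply Lemma
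\ref{sieve} on each slice, with $B_i = e^{\beta_i(T)}$, $B = e^Y$ and $R \ll e^{C|\tau_J|}$. Since
$B_{\ast} = e^{\chi^+(T) - \chi_0^+(T_J)}$, the main terms add up to $\theta_{s, J}(\tau_J)$, and
the error terms give \eqref{stab}.\\

We return to \eqref{cone} and integrate over the bad variables, which are bounded. Renumbering
the good indices as $1, \ldots, \ell'$, we are left with
$$\int_{[0, \infty)^{\ell'}} f_s(\tau) \prod_{j \leq \ell'} e^{-(s - a_j) p_j \tau_j}\, d\tau.$$
By \eqref{stab}, applied to the sets $J$ that contain all bad indices, the function $f_s$
satisfies the hypotheses of Lemma \ref{decomp} with $M = 1 + |s|$. The resulting functions
$g_{s, J}$ are entire in $s$, and for $\Re s > a$ the last display equals
$$\sum_{J \subseteq \{1, \ldots, \ell'\}}\ \prod_{j \notin J} \frac{1}{p_j (s - a_j)}
\int_{[0, \infty)^J} g_{s, J}(\tau_J) \prod_{j \in J} e^{-(s - a_j) p_j \tau_j}\, d\tau_J.$$
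Choose $\delta_0 > 0$ so small that $\delta_0 \sum_j p_j < \eta$ and that no $a_j$ lies in
$[a - \delta_0, a)$. By \eqref{aj} the integrals are holomorphic and $O(1 + |s|)$ in
$\Re s \geq a - \delta_0$. We sum over the finitely many cones, parabolic subgroups and twists.
It follows that $Z(s)$ continues to $\Re s \geq a - \delta_0$ for some $\delta_0 > 0$, with at most
one pole, at $s = a$, and that $Z(s) \ll 1 + |s|$ away from it.

It remains to deduce \eqref{main}. As $X$ is unirational, $K_X$ is not pseudo-effective. Thus
$a > 0$, and we may assume $\delta_0 < a$. For $0 < \kappa < 1/2$ choose a smooth majorant and a
smooth minorant of $\mathbf{1}_{[0, 1]}$ on $[0, \infty)$ that agree with it outside
$[1 - \kappa, 1 + \kappa]$ and have $j$-th derivative $O(\kappa^{-j})$. Their Mellin transforms
are $1/s + O(\kappa)$ near $s = a$ and $O(\kappa^{-2} |s|^{-3})$ on vertical lines. By Mellin
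inversion and a contour shift, the counting function differs from the residue in \eqref{main} by
$$\ll \kappa B^a (\log B)^C + \kappa^{-2} B^{a - \delta_0}.$$
The choice $\kappa = B^{-\delta_0/3}$ proves Theorem \ref{thm} with $\delta = \delta_0/4$.

\section{Proof of Corollaries \ref{cor1} and \ref{cor2}}

Let $E = E_1 \times \ldots \times E_r$ be a product of field extensions of $k$ of degrees $n_i$,
and let $n = \sum_i n_i$. Put
$$V = E^2, \qquad G = ({\rm GL}_2 \times \Res_{E/k} \Gm)/\{(z, z^{-1}) : z \in \Gm\}.$$
Over $\bar k$, a point of $V$ consists of $n$ vectors in the plane. We denote the determinant of
the $\iota$-th and the $\kappa$-th vector by $z_{\iota\kappa}$.

For Corollary \ref{cor1} we take $n = 5$, and $V^{\circ}$ is the set where no vector is zero and
no three are proportional. Over $\bar k$ the quotient is the quintic del Pezzo surface. Its lines
are the divisors $z_{\iota\kappa} = 0$, and its automorphism group $S_5$ permutes the five
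vectors. Since $H^1(k, S_5)$ classifies the algebras $E$, every smooth quintic del Pezzo surface
over $k$ arises in this way. This description is due to Skorobogatov \cite[\S 3.1]{Sk}.

For Corollary \ref{cor2} we take $k = \Q$ and $E = \Q^6$, and we give the vectors the weights
$2, 1, 1, 1, 1, 1$. Let $V^{\circ}$ be the set where no vector is zero and any set of proportional
vectors has weight at most $3$. As the total weight is odd, this is both the stable and the
semistable locus, and the quotient $X$ is projective. At least three directions occur, so the
action is free and $X$ is smooth. The fifteen products of the form $z_{12} z_{34} z_{56}$ have no
common zero on $V^{\circ}$. They define a morphism over $\Q$ from $X$ to the cubic \eqref{segre},
which identifies the configurations of distinct points with the complement of the fifteen planes
\cite{DO, HMSV}. This complement is given by $x_i + x_j \neq 0$ for all $i \neq j$. The square of
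the character of these products is $\chi$, so $\max_i |x_i|^2$ is an anticanonical height on $X$.

In both cases $X$ is a linear quotient, $L = -K_X$ is big, $a = 1$, some $n_i$ is odd, and $V_U$
is the set where all $z_{\iota\kappa}$ are non-zero. After conjugation, a cocharacter $\mu$ acts
diagonally, and in each plane the first coordinate has weight at least that of the second. If
$V_{\mu}$ meets $V_U$, it is therefore either $V$ or the hyperplane on which the second coordinate
of one vector vanishes. Either way $GV_{\mu} = V$. Hence $U \subseteq U_0$, and Theorem \ref{thm}
applies. Both corollaries will follow once we have shown that $\Pic X$ has rank $r$ and
\begin{equation}\label{goal}
\lim_{s \to 1^+} (s - 1)^r Z(s) = (r - 1)!\, c_{X, H}.
\end{equation}

We first record some facts about $G$. It is a central extension of ${\rm PGL}_2$ by
$\Res_{E/k} \Gm$. For a field $K \supseteq k$, a class in $H^1(K, G)$ therefore gives a quaternion
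algebra that is split by $E \otimes K$. Since $E \otimes K$ has a factor of odd degree, this
algebra is split, and Hilbert's Theorem 90 shows that $H^1(K, G)$ is trivial. Thus $\pi$ is
surjective on points over $k$ and over each $k_w$, and no twists occur.

The Galois module $\Pic X_{\bar k}$ consists of the characters $\det^c \prod t_{\iota}^{b_{\iota}}$
with $\sum b_{\iota} = 2c$. It is the kernel of the sum map $\Z^n \to \Z/2\Z$, which is surjective
on Galois invariants. Hence $\Pic X$ has rank $r$ and $H^1(k, \Pic X_{\bar k}) = 0$. The derived
group of $G$ is ${\rm SL}_2$, so $\Pic G$ equals this cohomology group and vanishes too. By
\cite[Th\'eor\`eme 10.1]{Sa} and the fact that ${\rm SL}_2$ has Tamagawa number $1$, the Tamagawa
number of $G$ is $\#\Pic G$ divided by the number of locally trivial classes in $H^1(k, G)$. It is
therefore $1$.\\

Let $d = [k : \Q]$. For $u \in \R^r$ let $e^u$ be the central element that multiplies
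$E_i^2 \otimes_{\Q} \R$ by $e^{u_i}$, so that $\chi(u) = 2d \sum_i n_i u_i$. Write
$G(\A) = \{e^u\} \times G(\A)^1$, split the Haar measure accordingly, and put
$[G] = G(k) \backslash G(\A)^1$. Define
$$\Psi(u) = e^{-\chi(u)} \int_{[G]} \Theta_1(e^u g)\, dg.$$
Since $\Phi_s = (1 + O(s - 1)) \Phi_1$, formula \eqref{zeta} shows that the left hand side of
\eqref{goal} is
\begin{equation}\label{limit}
\lim_{\lambda \to \infty} \int_{\R^r} e^{-\chi(u)} \Psi(\lambda u)\, du.
\end{equation}

By Lemma \ref{reduction}, an integral over $[G]$ can be taken over elements $g = a_t \gamma$.
Here $a_t = {\rm diag}(e^t, e^{-t})$ at the infinite places, $t \geq 0$, the element $\gamma$
lies in a fixed compact set, and the range $t \geq t_0$ has measure $O(e^{-2dt_0})$. A vector
contributing to $\Theta_1(e^u g)$ lies in a fixed lattice, and its components
$(x_i, y_i) \in E_i^2$ satisfy $x_i \ll e^{u_i + t}$ and $y_i \ll e^{u_i - t}$ at all infinite
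places. There are two possibilities.

(i) No $y_i$ is zero. Then $u_i \geq t - C$ for all $i$, and there are $O(e^{\chi(u)})$ such
vectors.

(ii) Some $y_i$ is zero. As the vector lies in $V_U$, we have $n_i = 1$ and $y_j \neq 0$ for
$j \neq i$, whence $u_j \geq t - C$. On the support of $\phi_w$ the $i$-th component lies in a
compact subset of $k_w^2 \setminus \{0\}$, and it is primitive for almost all $w$. So $x_i$ is a
unit outside a fixed finite set of places, has bounded valuation at the remaining finite places,
and is of exact order $e^{u_i + t}$ at the infinite places. By the product formula
$t = -u_i + O(1)$, and $x_i$ lies in a fixed finite set. There are $O(e^{\chi(u) + 2dt})$ such
vectors.

It follows that $\Psi$ is bounded and supported within bounded distance of the cone
$$\mathcal{D} = \mathcal{D}_0 \cup \bigcup_{n_i = 1} \mathcal{D}_i, \qquad
\mathcal{D}_0 = [0, \infty)^r, \qquad
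\mathcal{D}_i = \{u : u_i \leq 0,\ u_j \geq -u_i \text{ for } j \neq i\}.$$
On this cone $\chi(u) \gg |u|$. We claim that
\begin{equation}\label{ray}
\lim_{\lambda \to \infty} \Psi(\lambda u) = \vol([G]) \int_{V(\A)} \Phi_1
\end{equation}
for $u$ in the interior of $\mathcal{D}_0$ or of some $\mathcal{D}_i$, where $V(\A)/V(k)$ has
volume $1$.

In the interior of $\mathcal{D}_0$ only case (i) occurs for large $\lambda$. The polynomials
$F_1, \ldots, F_l$ are coprime, since $V \setminus V^{\circ}$ has codimension at least $2$. For
fixed $g$, Lemma \ref{sieve} gives
$e^{-\chi(\lambda u)} \Theta_1(e^{\lambda u} g) \to \int \Phi_1$; the points outside $V_U$ are
negligible as before. Now \eqref{ray} follows by bounded convergence.

In the interior of $\mathcal{D}_i$ only case (ii) occurs, with this index $i$ and
$t = -\lambda u_i + O(1)$. Write $V = k^2 \oplus V'$, where $k^2$ is the $i$-th component, and put
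$$\Theta'(g) = \sum_{0 \neq v \in k^2} \int_{V'(\A)} \Phi_1\bigl(g^{-1}(v, v')\bigr)\, dv'.$$
For large $\lambda$, the argument in (ii) confines $\Theta'(e^{\lambda u} g)$ to the same range of
$t$ and the same finite set of $v$. The coordinates of $V'$ run over intervals of length between
$e^{c\lambda}$ and $e^{C\lambda}$, with $c, C > 0$ depending on $u$. The set
$V \setminus V^{\circ}$ meets each slice $\{v\} \times V'$ with $v \neq 0$ in codimension at least
$2$, because $G$ permutes these slices transitively. Hence Lemma \ref{sieve} gives, uniformly
in $g$,
$$\Theta_1(e^{\lambda u} g) = \Theta'(e^{\lambda u} g) + o(e^{\chi(\lambda u) + 2dt}).$$
The error contributes $o(1)$ to $\Psi(\lambda u)$. Siegel's mean value formula \cite[\S 3.4]{We}
states that for integrable $F$ on $\A^2$ the mean of $\sum_{v \neq 0} F(h^{-1} v)$ over
$h \in {\rm SL}_2(k) \backslash {\rm SL}_2(\A)$ is $\int F$. Thus the mean of $\Theta'(hg)$ is
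$|\chi(g)| \int \Phi_1$ for every $g \in G(\A)$. As ${\rm SL}_2$ is normal in $G$, we obtain
\eqref{ray} again.

By dominated convergence, \eqref{limit} equals
\begin{equation}\label{constant}
\int_{\mathcal{D}} e^{-\chi(u)}\, du \cdot \vol([G]) \cdot \int_{V(\A)} \Phi_1.
\end{equation}

It remains to compare this with Peyre's constant. The surjectivity of $\pi$ on local points shows
that $X$ has weak approximation. Since $H^1(k, \Pic X_{\bar k}) = 0$, we have by definition
$$(r - 1)!\, c_{X, H} = \tau_H(X(\A)) \int_{{\rm Eff}(X)^{\vee}} e^{-\chi(u)}\, du,$$
where $\tau_H$ is Peyre's Tamagawa measure and $du$ gives covolume $1$ to the lattice dual to
$\Pic X$. We use this normalization of $du$ in \eqref{constant}. The $z_{\iota\kappa}$ generate
the ring of ${\rm SL}_2$-invariants, so their classes generate the effective cone over $\bar k$.
The dual cone is given by $u_{\iota} + u_{\kappa} \geq 0$ for $\iota \neq \kappa$, where each
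$u_i$ is repeated $n_i$ times. This is precisely $\mathcal{D}$.

Let $\omega_G$ be an invariant volume form on $G$, and write $|\omega_G|_w = c_w\, dg_w$. Peyre's
local measure $\tau_w$ on $X(k_w)$ is the quotient of the $G$-invariant measure
$h_w^{-1} |dv|_w$ by $|\omega_G|_w$. By \eqref{orbital},
$$\int_{V(k_w)} \phi_w h_w^{-1} |dv|_w = c_w\, \tau_w(X(k_w)).$$
The Tamagawa measures of $G$ and $X$ are both regularized by the Artin $L$-function of
$\Pic X_{\bar k}$, with mutually inverse factors. The powers of the discriminant of $k$ match,
because $\dim V = \dim G + \dim X$. Taking the product over $w$, we see that
$(\int \Phi_1)\, dg$ is $\tau_H(X(\A))$ times the Tamagawa measure of $G$. As $G$ has Tamagawa
number $1$, the last two factors in \eqref{constant} multiply to $\tau_H(X(\A))$. This proves
\eqref{goal}, and with it both corollaries.

\begin{thebibliography}{HMSV}

\bibitem[Ar]{Ar} J. Arthur, \emph{A trace formula for reductive groups I: terms associated to
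classes in $G(\Q)$}, Duke Math. J. \textbf{45} (1978).

\bibitem[BT]{BT} V. Batyrev, Yu. Tschinkel, \emph{Manin's conjecture for toric varieties},
J. Algebraic Geom. \textbf{7} (1998).

\bibitem[BD]{BD} C. Bernert, U. Derenthal, \emph{Points of bounded height on quintic del Pezzo
surfaces over number fields}, arXiv:2405.20293.

\bibitem[BDW]{BDW} C. Bernert, U. Derenthal, F. Wilsch, \emph{Equidistribution and the torsor
method}, arXiv:2607.14866.

\bibitem[BFG]{BFG} C. Bernert, L. Faisant, J. Glas, \emph{Motivic counting of curves on split
quintic del Pezzo surfaces}, arXiv:2603.27668.

\bibitem[BeD]{BeD} S. Bettin, K. Destagnol, \emph{The power-saving Manin--Peyre's conjectures for
a senary cubic}, arXiv:1805.02756.

\bibitem[Bh]{Bh} M. Bhargava, \emph{The density of discriminants of quartic rings and fields},
Ann. of Math. \textbf{162} (2005).

\bibitem[Br1]{Br1} R. de la Bret\`eche, \emph{Nombre de points de hauteur born\'ee sur les
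surfaces de del Pezzo de degr\'e 5}, Duke Math. J. \textbf{113} (2002).

\bibitem[Br2]{Br2} R. de la Bret\`eche, \emph{R\'epartition des points rationnels sur la cubique
de Segre}, Proc. London Math. Soc. \textbf{95} (2007).

\bibitem[BF]{BF} R. de la Bret\`eche, \'E. Fouvry, \emph{L'\'eclat\'e du plan projectif en quatre
points dont deux conjugu\'es}, J. Reine Angew. Math. \textbf{576} (2004).

\bibitem[Bro]{Bro} T. Browning, \emph{Revisiting the Manin--Peyre conjecture for the split del
Pezzo surface of degree 5}, New York J. Math. \textbf{28} (2022).

\bibitem[BHB]{BHB} T. Browning, D. R. Heath-Brown, \emph{The geometric sieve for quadrics},
Forum Math. \textbf{33} (2021).

\bibitem[DO]{DO} I. Dolgachev, D. Ortland, \emph{Point sets in projective spaces and theta
functions}, Ast\'erisque \textbf{165} (1988).

\bibitem[Ek]{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem},
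Comment. Math. Univ. St. Pauli \textbf{40} (1991).

\bibitem[FMT]{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, \emph{Rational points of bounded height on
Fano varieties}, Invent. Math. \textbf{95} (1989).

\bibitem[HBL]{HBL} D. R. Heath-Brown, D. Loughran, \emph{Manin's conjecture for quintic del Pezzo
surfaces with a conic bundle structure}, arXiv:2506.02829.

\bibitem[Ho]{Ho} W. Hoeffding, \emph{A class of statistics with asymptotically normal
distribution}, Ann. Math. Statist. \textbf{19} (1948).

\bibitem[HMSV]{HMSV} B. Howard, J. Millson, A. Snowden, R. Vakil, \emph{A description of the outer
automorphism of $S_6$, and the invariants of six points in projective space}, J. Combin. Theory
Ser. A \textbf{115} (2008).

\bibitem[Le]{Le} J. Levy, \emph{A truncated integral of the Poisson summation formula},
Canad. J. Math. \textbf{53} (2001).

\bibitem[Pe]{Pe} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano},
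Duke Math. J. \textbf{79} (1995).

\bibitem[Po]{Po} B. Poonen, \emph{Squarefree values of multivariable polynomials},
Duke Math. J. \textbf{118} (2003).

\bibitem[Sa]{Sa} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques
lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981).

\bibitem[SS]{SS} M. Sato, T. Shintani, \emph{On zeta functions associated with prehomogeneous
vector spaces}, Ann. of Math. \textbf{100} (1974).

\bibitem[Sk]{Sk} A. Skorobogatov, \emph{Torsors and rational points}, Cambridge Tracts in
Mathematics \textbf{144}, 2001.

\bibitem[VW]{VW} R. C. Vaughan, T. D. Wooley, \emph{On a certain nonary cubic form and related
equations}, Duke Math. J. \textbf{80} (1995).

\bibitem[We]{We} A. Weil, \emph{Adeles and algebraic groups}, Progress in Mathematics \textbf{23},
Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
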